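\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\bH}{\mathbb H}\newcommand{\Pb}{\mathbb P}\newcommand{\Eb}{\mathbb E}
\newcommand{\G}{\Gamma}\newcommand{\ba}{\backslash}\newcommand{\e}{\epsilon}
\newcommand{\cE}{\mathcal E}\newcommand{\cR}{\mathcal R}\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}\newcommand{\cY}{\mathcal Y}\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}\newcommand{\cA}{\mathcal A}
\newcommand{\sN}{\mathsf N}\newcommand{\sM}{\mathsf M}
\newcommand{\SO}{\operatorname{SO}}\newcommand{\BR}{\operatorname{BR}}
\newcommand{\Leb}{\operatorname{Leb}}\newcommand{\Ent}{\operatorname{Ent}}

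\begin{document}
\title[Unipotent flows and Fuchsian ends]{Classification of unipotent invariant measures for hyperbolic manifolds with Fuchsian ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G\ba\bH^n$, $n\ge3$, be a convex cocompact manifold with Fuchsian ends and critical exponent $\delta$, and let $U$ have codimension one in a horospherical subgroup. Oh, and Lee and Oh, asked whether every locally finite $U$-ergodic measure on the non-wandering set is the Burger-Roblin measure of a closed orbit. Assume $\delta>n/2$, which is automatic for $n\ge4$. We show that the answer is yes if the stabilizer of every non-closed hyperplane has critical exponent less than $\delta-1$, and no if one of these exponents exceeds $\delta-1$. The first case includes all arithmetic examples. We construct counterexamples in every dimension $n\ge3$.
\end{abstract}

\maketitle
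\tableofcontents

\section{Introduction}
Ratner's theorem \cite{Ra} identifies the ergodic probability measures of a unipotent flow as the volume measures of closed orbits. On a homogeneous space of infinite volume, most recurrent unipotent orbits are described by infinite measures, to which her theorem does not apply. For a full horospherical subgroup and a geometrically finite group, all locally finite invariant measures are known \cite{Bu,Ro,Wi}. For smaller unipotent groups, classification theorems have been obtained on product spaces: for joinings by Mohammadi and Oh \cite{MO2} and Pan \cite{Pan}, and for products with a cocompact factor in \cite{MO3}. There a projection of the measure is known beforehand, and it supplies the information on return times. In this article we treat a non-horospherical unipotent subgroup of a simple group, with no assumption on the measure.

Let $n\ge3$ and $G=\SO(n,1)^\circ$. Throughout, $\G<G$ is a torsion-free convex cocompact subgroup of infinite co-volume such that $\G\ba\bH^n$ has \emph{Fuchsian ends}: its convex core has non-empty interior and totally geodesic boundary. For $n=3$ these are the rigid acylindrical manifolds. Let $\Lambda$ be the limit set and $\delta$ the critical exponent of $\G$; one has $n-2<\delta<n-1$. Set $X=\G\ba G$.

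Let $H\simeq\SO(n-1,1)^\circ$ be the stabilizer of an oriented hyperplane, $A<H$ a one-parameter diagonalizable subgroup, and $N$ its expanding horospherical subgroup in $G$. Write
\[
N=UV,\qquad U=N\cap H\simeq\R^{n-2},\qquad V\simeq\R .
\]
When $n=3$, every one-parameter unipotent subgroup of $G=\operatorname{PSL}_2(\mathbb C)$ is conjugate to $U$. Let $\cE\subset X$ be the set of frames whose backward endpoint lies in $\Lambda$. All $U$-orbits outside $\cE$ are closed, so we consider only $\cE$.

The set $\cE$ carries the Burger-Roblin measure $m^{\BR}$, which is $U$-ergodic \cite{MO1,MS}. Each closed $H$-orbit meeting $\cE$ carries its own Burger-Roblin measure.

\begin{dfn}
An \emph{ergodic measure} is a non-zero $U$-invariant ergodic Radon measure on $\cE$. It is \emph{homogeneous} if it is proportional to $m^{\BR}$, or to a $V$-translate of the Burger-Roblin measure of a closed $H$-orbit.
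\end{dfn}

McMullen, Mohammadi and Oh \cite{MMO1,MMO2} for $n=3$, and Lee and Oh \cite{LO} in general, proved that every $U$-orbit closure in $\cE$ is the support of a homogeneous measure. Oh \cite[\S7]{Oh} for $n=3$, and Lee and Oh \cite[\S1]{LO} in general, asked whether \emph{every ergodic measure is homogeneous}. Miller \cite{Mi} recently classified the $H$-invariant measures, and we use his theorem.

The answer depends on the hyperplanes that are not closed. For a hyperplane $P\subset\bH^n$, let $\G_P$ be the stabilizer in $\G$ of its unit normal vector and $\delta_P$ the critical exponent of $\G_P$. We call $P$ \emph{closed} if the corresponding $H$-orbit is closed in $X$.

\begin{thm}[Measure classification]\label{main}
Suppose that $\delta>n/2$, as is always the case when $n\ge4$. If $\delta_P<\delta-1$ for every non-closed hyperplane $P$, then every ergodic measure is homogeneous.
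\end{thm}

\begin{cor}\label{arith}
Suppose that $\G$ is contained in an arithmetic lattice, and that $n\ge4$ or $\delta>3/2$. Then every ergodic measure is homogeneous.
\end{cor}

The threshold $\delta-1$ is sharp.

\begin{thm}[Measures on non-closed orbits]\label{exotic}
Suppose that some non-closed hyperplane $P$ satisfies $\delta_P>\max\{\delta-1,\frac{n-2}2\}$. Then there is an ergodic measure which is not homogeneous. It is carried by a $V$-translate of a single non-closed $H$-orbit.
\end{thm}

\begin{thm}\label{example}
For every $n\ge3$, some $\G$ satisfies the hypothesis of Theorem \ref{exotic}. Hence the question of Oh and Lee-Oh has a negative answer in every dimension.
\end{thm}

For $\delta>n/2$ this answers the question for $U$, except when the largest $\delta_P$ among non-closed hyperplanes equals $\delta-1$. We do not settle that case. We also obtain no classification when $n=3$ and $\delta\le3/2$, and we do not treat subgroups of higher codimension in $N$.

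We now describe the proof. As in Ratner's work, we follow two nearby generic orbits until they drift apart along $V$. This gives extra invariance only if the returns to a compact set are well spread at the scale where the drift occurs. This is the window property of \cite{MO2}. We cannot prove it at all scales. Instead we prove it at most scales, from matching upper and lower bounds for the growth of the number of returns (\S\ref{s:window}). A counting argument then finds a pair of orbits that diverges at one of these scales, unless the measure lives on one $H$-orbit (\S\ref{s:rigid}).

The upper bound comes from the same rigidity statement. Faster growth would produce an invariant measure, and that measure must live on a non-closed orbit with a large stabilizer (\S\ref{s:upper}). This also proves Theorem \ref{exotic}. For the lower bound we run a reversible random walk along the hyperplanes. We show by an entropy argument that its stationary measures come from $H$-invariant measures, and apply Miller's theorem (\S\ref{s:lower}).

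\medskip
\noindent{\bf Notation.}
We put $k=n-2$ and $\beta_0=\max\{k/2,k-1\}$, so that $\delta>n/2$ is equivalent to $\delta-1>\beta_0$. Logarithms are to base $2$, and hyperbolic distances are divided by $\ln2$. Thus orbits of $\G$ grow like $2^{\delta s}$. We fix $o\in\bH^n$ and write $|\gamma|=d(o,\gamma o)$. We parametrize $N$ by $u_z=u_tv_r$ for $z=(t,r)\in\R^k\times\R$, and $A$ by $a_{-s}u_za_s=u_{2^sz}$. Each $w$ in $\cC=\{w\in\R^{n,1}:\langle w,w\rangle=1\}$ is normal to a hyperplane $P_w$. The group $H$ is the stabilizer of a vector $w_0\in\cC$ with $o\in P_{w_0}$, and $P_g:=P_{gw_0}$. The norm $\|\cdot\|$ is Euclidean. The symbols $\ll$, $\asymp$, $O(\cdot)$ have their usual meaning.

\section{Basic properties of hyperplane sections}
\subsection{The limit set seen from a frame}
Let $g^\pm$ be the endpoints of the geodesic of $g\in G$. The map $z\mapsto(gu_z)^+$ identifies $\R^{k+1}\cup\{\infty\}$ with $\partial\bH^n$. It sends $\infty$ to $g^-$ and $\R^k\cup\{\infty\}$ to $\partial P_g$. For $x=[g]$, let $\Lambda_x$ be the preimage of $\Lambda$. Then
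\[
\Lambda_{xu_za_s}=2^s(\Lambda_x-z),\qquad \cE=\{x:\infty\in\Lambda_x\}.
\]
If $x$ stays in a compact set, then $\Lambda_x$ meets a fixed ball. The sets
\[
\cR=\{x\in\cE:0\in\Lambda_x\},\qquad\Omega=\{x\in\cE:\Lambda_x\cap\{|z|\le1\}\neq\emptyset\}
\]
are compact. We have $\Omega a_{-s}\subset\Omega$ for $s\ge0$, and $\bigcup_s\Omega a_s=\cE$. Fix a bounded Borel set $\tilde\Omega\subset G$ which maps bijectively onto $\Omega$, and put
\[
\cL(x,T)=\Leb\{t\in[-T,T]^k:xu_t\in\Omega\}.
\]

The next lemma is a form of the thickness property of \cite{MMO1}.

\begin{lem}\label{thick}
There is $\beta_1>k-1$ such that for $x\in\cR$ and $0<\e\le r$, the set $\{t\in\R^k\cap\Lambda_x:|t|\le r\}$ contains $\gg(r/\e)^{\beta_1}$ points that are $\e$-separated.
\end{lem}
\begin{proof}
The components of $\R^{k+1}-\Lambda_x$, which we call holes, are balls or half-spaces. Two holes of diameter at least $r$ are at distance $\gg r$. Hence there is $c>0$ with the following property. If $z\in\Lambda_x$ and $I$ is a segment of length at least $r/2$ within distance $cr$ of $z$, then $I$ or its reflection in $z$ meets $\Lambda_x$. Otherwise both would lie in one hole, which would contain $z$.

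Applied to collinear segments, this shows that every line section of $\Lambda_x$ is uniformly perfect. So it has $\gg(r/\e)^\alpha$ separated points within distance $r$ of each of its points, for a fixed $\alpha>0$. Applied with $z=0$, it shows that $\gg(r/\e)^{k-1}$ parallel $\e$-separated lines of $\R^k$ meet $\Lambda_x$ within distance $r/2$ of $0$. Take $\beta_1=k-1+\alpha$.
\end{proof}

Let $\cH$ be the convex hull of $\Lambda$, and $\cH_\rho$ the set of its points at distance more than $\rho$ from $\partial\cH$. Fix $\rho_0>0$ such that the boundary hyperplanes of $\cH$ are at least $10\rho_0$ apart. Conjugating $\G$, we assume $o\in\cH_{3\rho_0}$.

\begin{lem}\label{deep}
Let $P$ be a hyperplane.
\begin{enumerate}
\item If $\partial P$ contains two limit points, then $P$ is a boundary hyperplane or meets the interior of $\cH$.
\item If $P$ meets the interior of $\cH$, then it meets $\cH_{2\rho_0}$, and $P\cap\cH_{\rho_0}$ is connected.
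\item If $P$ meets the closure of $\cH_{\rho_0}\cap B(o,R)$, then $\partial P\cap\Lambda$ has spherical diameter $\gg_R1$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) holds because $\cH$ is locally a half-space at each boundary point.

For (2), the signed distance to a boundary hyperplane is the $\operatorname{arcsinh}$ of a linear functional. On $P$ it is unbounded above if it is positive somewhere, and its level sets in $P$ are connected. So we can move out of a collar of $\partial\cH$ inside $P$, and we can push any path around the collars along these level sets.

If (3) failed, a limit of such hyperplanes would have its boundary in the closure of a single hole. It would then miss the interior of $\cH$.
\end{proof}

\subsection{Closed orbits}
Call $P$ \emph{Zariski dense} if $\G_P$ preserves no totally geodesic subspace of dimension at most $k$. Equivalently, $\G_P$ is Zariski dense in the stabilizer of the normal vector. That vector then spans the fixed space of a finitely generated subgroup, so there are only countably many such $P$.

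Suppose $[g]H$ is closed and meets $\cE$. Then it meets $\cR$ in a non-empty compact set. Hence $\G_{P_g}$ is convex cocompact with limit set $\partial P_g\cap\Lambda$, and $P_g$ is Zariski dense by Lemma \ref{thick}. Let $Y_\partial$ be the union of the orbits of the boundary hyperplanes. Let $\cY$ be the countable family of finite unions of closed orbits meeting $\cE$ which contain $Y_\partial$ and are invariant under change of orientation.

Let $\mathsf e$ be a null vector representing the forward endpoint of the identity frame. For $g\in G$ and $w\in\cC$, set
\[
p_{g,w}(t)=\langle w,gu_t\mathsf e\rangle .
\]
This polynomial has the form $a+b\cdot t+c|t|^2$, and its coefficients are the coordinates of the component of $g^{-1}w$ orthogonal to $w_0$. We normalize $\mathsf e$ so that $p_{g,gv_rw_0}\equiv r$, and write $\|p\|$ for the largest absolute value of a coefficient. We have
\begin{equation}\label{scale}
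p_{gu_ta_s,w}(y)=2^sp_{g,w}(t+2^{-s}y).
\end{equation}
Consequently
\begin{equation}\label{tangent}
\|p_{ga_{-s},w}\|\to0\text{ along some }s\to\infty\iff\pm w\in gVw_0 .
\end{equation}

\begin{lem}\label{poly}
Let $p$ be such a polynomial with $\|p\|=1$, let $B\subset\R^k$ be a fixed ball, and let $0<\e<1$. The set $B\cap\{|p|\le\e^2\}$ is covered by $O(\e^{1-k})$ balls of radius $\e$. The set $B\cap\{|p|\le\e\}$ is covered by $O(\e^{-\beta_0})$ such balls.
\end{lem}
\begin{proof}
If $|\nabla p|\gg1$ on $B$, both sets lie within $O(\e)$ of a sphere or a plane. Otherwise $p=c(|t-t_0|^2-\lambda)$ with $|c|\asymp1$. Then $\{|p|\le\eta\}$ lies in a ball of radius $O(\sqrt\eta)$, or in a shell of radius $\sqrt\lambda\ge\sqrt\eta$ and thickness $O(\eta/\sqrt\lambda)$. Both bounds follow.
\end{proof}

For $Y\in\cY$ the set $\cC_Y=\{gw_0:[g]\in Y\}$ is closed and discrete. Put
\[
d_Y([g])=\min_{w\in\cC_Y}\|p_{g,w}\|.
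\]
We have $d_Y(xh)\asymp d_Y(x)$ for $h$ in a bounded subset of $H$. On a compact subset of $G$, at most one pair $\pm w\in\cC_Y$ makes $\|p_{g,w}\|$ smaller than a constant depending on $Y$. By \eqref{tangent}, for $x\in\cE$,
\begin{equation}\label{YV}
d_Y(xa_{-s})\to0\iff x\in YV .
\end{equation}
By Lemma \ref{deep} and compactness, we also have:
\begin{equation}\label{neardeep}
\parbox{0.82\textwidth}{if $[g]$ is close enough to $\{x\in\cR:d_{Y_\partial}(x)\ge\rho\}$, then $P_g$ meets $\cH_{2\rho_0}$ within distance $O_\rho(1)$ of $go$.}
\end{equation}

\begin{lem}\label{branch}
There are $\beta_2>k-1$ and $L_0\in\mathbb N$ with the following property. Let $Y\in\cY$, let $\rho$ be small enough, and let $x\in\cR$ with $d_Y(x)\ge\rho$. Then there are at least $2^{\beta_2L_0}$ points $|t|\le1$, mutually $10\cdot2^{-L_0}$-separated, such that $y=xu_ta_{L_0}$ lies in $\cR$ and $d_Y(y)\ge\rho$.
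\end{lem}
\begin{proof}
Let $p$ be the polynomial realizing $d_Y(x)$. By Lemmas \ref{thick} and \ref{poly}, there is $t_0\in\R^k\cap\Lambda_x$ with $|t_0|\le1/2$ such that $|p|\ge c\|p\|$ on $B(t_0,c)$. Here $c>0$ depends only on $\G$. Apply Lemma \ref{thick} in $B(t_0,c)$, with $k-1<\beta_2<\beta_1$ and $L_0$ large. By \eqref{scale}, the norm of $p$ does not decrease at the resulting frames. All other elements of $\cC_Y$ stay at distance $\gg_Y2^{-L_0}$, which exceeds $\rho$ when $\rho$ is small.
\end{proof}

\subsection{Growth exponents}
Let $\Omega^+\supset\Omega$ be the compact set of all $x\in X$ such that $\Lambda_x$ meets both $\{|z|\le k+1\}$ and $\{|z|\ge2k+2\}\cup\{\infty\}$. The \emph{children} of $x$ are the frames $xu_{e/2}a_1$ with $e\in\{0,1\}^k$. The descendants at depth $s$ correspond to the dyadic cubes of side $2^{-s}$ in $[0,1)^k$.

The first condition defining $\Omega^+$ passes from a child to its parent, and the second from a parent to its children. So a descending path with both ends in $\Omega^+$ stays in $\Omega^+$. Let $\sN_s(x)$ be the number of descendants of $x$ at depth $s$ which lie in $\Omega^+$.

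\begin{dfn}
For $Y\in\cY$, let $\beta(Y)$ be the infimum of all $\beta\ge\beta_0$ such that, for every $\rho>0$,
\[
\sup\{2^{-\beta s}\sN_s(x):s\ge0,\ x\in\Omega^+,\ d_Y(x)\ge\rho\}<\infty .
\]
Put $\beta^*=\inf_{Y\in\cY}\beta(Y)$.
\end{dfn}

We also count orbit points near a hyperplane. Fix $R_0$ large compared with the diameters of $\Omega^+$, $\tilde\Omega$ and the convex core. For $x=[g]$, put
\[
\sM_s(x)=\#\{\gamma\in\G:d(\gamma o,go)\le s,\ d(\gamma o,P_g)\le R_0\}.
\]
Then $\sN_s(x)\ll\sM_{s+R_0/2}(x)$ on $\Omega^+$.

\begin{lem}\label{count}
Let $Y\in\cY$ and $x\in\Omega^+$ with $d_Y(x)\ge\rho$, where $0<\rho\le1$.
\begin{enumerate}
\item If $\beta>\beta(Y)$, then $\sM_s(x)\ll_{\beta,\rho,Y}2^{\beta s}$.
\item There is $\rho_Y>0$, depending only on $Y$, with the following property. The number of descending paths of length $s$ in $\Omega^+$ which start at $x$, and whose later nodes all have $d_Y<\rho_Y$, is $\ll\rho^{-k}2^{\beta_0s}$.
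\end{enumerate}
\end{lem}
\begin{proof}
(1) There is a finite set $F\subset H$ such that each point of $P_g$ at distance $j$ from $go$ is within $O(1)$ of some $ghu_ta_jo$, with $h\in F$ and $t\in[0,1)^k$. If the point is close to $\G o$, then $\Lambda_{xh}$ meets $B(t,O(2^{-j}))$. For a constant $C$, the cubes containing $t$ at depths between $C$ and $j-C$ therefore give nodes of $\Omega^+$. So $\sM_s(x)$ is bounded by a constant times a sum of $O(s+1)$ terms $\sN_j(y)$, with $j\le s$, $y\in\Omega^+$ and $d_Y(y)\gg\rho$.

(2) If $\rho_Y$ is small, one vector $w\in\cC_Y$ realizes $d_Y$ at all the later nodes of the path. By \eqref{scale}, the corner $t$ of the last cube satisfies $|p_{g,w}(t)|\le2^{-s}$, while $\|p_{g,w}\|\ge\rho$. Apply the second part of Lemma \ref{poly}.
\end{proof}

\subsection{A closing lemma}
The double of the convex core is a closed hyperbolic manifold. By local rigidity \cite[Ch.~VI, VII]{Rag}, a conjugate of $\G$ has entries in a number field. This gives the following estimate for some $C_0=C_0(\G)$:
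\begin{equation}\label{liouville}
\parbox{0.82\textwidth}{if $T\ge1$, and all $\gamma\in\Sigma\subset\G$ satisfy $|\gamma|\le T$ and $\|\gamma w-w\|\le\e$, then a vector fixed by $\Sigma$ lies within $2^{C_0T}\e$ of $w$.}
\end{equation}
Indeed, word length in $\G$ is $O(|\gamma|)$. So every non-zero minor formed from rows of the matrices $\gamma-1$ has height $2^{O(T)}$, and hence absolute value at least $2^{-O(T)}$. Now apply Cramer's rule to a maximal independent set of rows.

Put $\kappa=1/(2C_0+3)$. The next lemma is in the spirit of the closing lemma of \cite{EMV}.

\begin{lem}\label{closing}
Let $x\in\Omega$ and $\theta>0$, and let $s_j,J_j\to\infty$ be sequences with bounded increments. Suppose that for all large $j$ there are $\gg2^{(k-1+\theta)J_j}$ points $t\in[-1,1]^k$, mutually $2^{-J_j}$-separated, such that $xa_{-s_j}u_ta_{J_j}=[g_t]$ with $g_t\in\tilde\Omega$, and such that the vectors $g_tw_0$ lie in a set of diameter $O(2^{-J_j/\kappa})$. Then $x\in[g_0]HV$ for some $g_0$ with $P_{g_0}$ Zariski dense.
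\end{lem}
\begin{proof}
Write $x=[g]$ and $ga_{-s_j}=\alpha_jg'$ with $\alpha_j\in\G$ and $g'\in\tilde\Omega$. Put $w=g'w_0$ and $J=J_j$. Then $g'u_ta_J=\gamma_tg_t$ with $\gamma_t\in\G$ and $|\gamma_t|\le J+O(1)$. Fix one $t_1$, and let $\Sigma_j=\{\gamma_t\gamma_{t_1}^{-1}\}$. Since $\gamma_t^{-1}w=g_tw_0$, the elements of $\Sigma_j$ move $w$ by $O(2^{J-J/\kappa})$. By \eqref{liouville}, they fix a vector $w_j\in\cC$ with $\|w_j-w\|\ll2^{-J}$.

The set $\Sigma_j$ preserves no totally geodesic subspace $P'$ of dimension at most $k$. If it did, the projections of the points $\gamma_to$ to $P'$ would belong to one $\G$-orbit and lie in a ball of radius $J+O(1)$ in $P'$. There would then be only $O(J2^{(k-1)J})$ of them. Hence $P_{w_j}$ is Zariski dense, and $w_j$ spans the fixed space of $\Sigma_j$.

The elements $\alpha_j^{-1}\alpha_{j+1}$ are bounded. Apply \eqref{liouville} to the union of $\Sigma_j$ with the corresponding conjugate of $\Sigma_{j+1}$. This shows that $w^*=\alpha_jw_j$ is independent of $j$ for large $j$. Since $\|p_{ga_{-s_j},w^*}\|\to0$, the claim follows from \eqref{tangent}.
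\end{proof}

\section{Window lemma at most scales}\label{s:window}
Let $\mu$ be a $U$-invariant Radon measure on $\cE$ with $\mu(\Omega)=1$.

\begin{dfn}\label{growth}
We say that $\mu$ has \emph{growth at least $\beta$} if for every $\e>0$ there is $Y\in\cY$ with the following property. For almost every $x\in\Omega$ and every $\rho>0$,
\[
\cL(x,s2^s)\ge2^{(\beta-\e)s}\quad\text{for all large integers $s$ with }d_Y(xa_{-s})\ge\rho .
\]
\end{dfn}

\subsection{A random dyadic grid}
Choose independently a point $x$ with law $\mu|_\Omega$, a uniform point $b_0\in[0,1)^k$, and uniform digits $e_1,e_2,\ldots\in\{0,1\}^k$. Put
\[
b_s=b_0+\sum_{j=1}^s2^{j-1}e_j,\qquad Q_s=[0,2^s)^k-b_s,\qquad x_s=xu_{-b_s}a_{-s}.
\]
The cubes $Q_s$ are nested and contain $0$. Each $x_s$ lies in $\Omega^+$ and is a child of $x_{s+1}$; we call $s$ its level. Define
\[
m_s(y)=\Leb\{t\in[0,2^s)^k:ya_su_t\in\Omega\},\qquad\tau_s(B)=2^{-ks}\mu(Ba_s),
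\]
and abbreviate $m_s=m_s(x_s)$.

By $U$-invariance, $x_s$ has law $m_s(y)\,d\tau_s(y)$. Moreover, given $\mathcal F_s=\sigma(x_s,e_{s+1},e_{s+2},\ldots)$, the point $b_s$ is uniformly distributed on the set whose measure is $m_s$. The $\sigma$-algebras $\mathcal F_s$ decrease. Since $\tau_s$ is $U$-invariant, $\Eb[m_s(x_su_t)/m_s]\le1$ for every $t$. Summing over integral $t$ gives
\begin{equation}\label{transport}
\Eb\big[\cL(x,s2^s)/m_s\big]\ll s^k\qquad(s\ge1).
\end{equation}

\subsection{Good scales}
Fix $\beta>\beta_0$ with $\beta\ge\beta^*$, and put $\theta=(\beta-k+1)/2>0$. Given $\e>0$ and $L\in\mathbb N$, call an index $i$ \emph{good} if the following hold with $s=iL$:
\begin{enumerate}
\item[(a)] $\sM_{L+R_0}(xa_{-s})\le2^{(\beta+\e)L}$;
\item[(b)] any $2^{(k-1+\theta)L}$ dyadic subcubes of $Q_s$ of side $2^{s-L}$ contain at most half of the measure of $\{t\in Q_s:xu_t\in\Omega\}$;
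\item[(c)] $\cL(x,2^{s+2})\le2^{2kL/\e}m_s$.
\end{enumerate}

\begin{prop}[Window lemma]\label{window}
Suppose that $\mu$ is ergodic, has growth at least $\beta$, and satisfies $\mu(YV)=0$ for all $Y\in\cY$. Let $\e$ be small and $L$ large in terms of $\e$. Then almost surely $m_s\ge2^{(\beta-\e)s}$ for all large $s$, and the indices which are not good have upper density $O(\e)$. The implied constant depends only on $\beta$ and $k$.
\end{prop}
\begin{proof}
Put $\eta=\e^2$ and take $\e'>0$ much smaller than $(\beta-\beta_0)\eta$. Choose $Y$ as in Definition \ref{growth} for $\e'$, and enlarge it so that $\beta(Y)<\beta+\e'$. The function $\limsup_s d_Y(xa_{-s})$ is $U$-invariant, and it is positive almost everywhere by \eqref{YV}. So there is $\rho\le\rho_Y$ such that almost surely $d_Y(x_s)\ge\rho$ for infinitely many $s$.

Call such levels \emph{far}, and call a maximal run of other levels an \emph{excursion}. By \eqref{transport} and the Borel-Cantelli lemma, almost surely
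\begin{equation}\label{farlow}
m_s\ge2^{(\beta-2\e')s}\quad\text{for all large far }s .
\end{equation}

\noindent{\bf Step 1: long excursions are rare.}
Call an excursion long if it has at least $r$ levels. Consider descending paths of length $S$ in $\Omega^+$ from a far node, in which long excursions occupy at least $\eta S$ levels. By Lemma \ref{count}(2), a long excursion of length $\ell$ can be chosen in $O(2^{\beta_0\ell})$ ways. Each complementary stretch starts at a far node, and can be chosen in $O(2^{(\beta+\e')\ell})$ ways if its length is $\ell$. There are $O(1+S/r)$ stretches in all.

For $r$ large, the implied constants and the choice of positions cost only $O(2^{\e'S})$. So the number of these paths is
\[
\ll2^{(\beta+2\e')S-(\beta-\beta_0)\eta S}.
\]
Given $x_S$, each path has probability at most $1/m_S$. By \eqref{farlow} and the Borel-Cantelli lemma, almost surely long excursions occupy at most $\eta S$ levels of $[0,S]$ for all large far $S$.

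In particular, the gap below a large far level $S$ has length at most $\eta S$. So the levels in long excursions have upper density $O(\eta)$. Since $m_s$ increases with $s$, \eqref{farlow} gives $m_s\ge2^{(\beta-\e)s}$ for all large $s$.

\noindent{\bf Step 2: condition (a).}
Outside long excursions, $d_Y(x_s)$ is bounded below. We have $\sM_{L+R_0}(xa_{-iL})\le\sM_{L+j+O(1)}(x_{iL+j})$. By Lemma \ref{count}(1), condition (a) holds for large $L$ unless all the levels $iL+j$ with $0\le j\le\e L/(2\beta)$ lie in long excursions. These indices have upper density $O(\eta/\e)=O(\e)$.

\noindent{\bf Step 3: condition (b).}
Let $h_i$ be the entropy of the distribution of $x_{(i-1)L}$ given $\mathcal F_{iL}$. Then
\[
h_i=\Eb\big[\log(m_{iL}/m_{(i-1)L})\mid\mathcal F_{iL}\big].
\]
The differences $\log(m_{iL}/m_{(i-1)L})-h_i$ are orthogonal and bounded in $L^2$, so they obey the strong law of large numbers. By Step 1,
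\[
\liminf_{\ell\to\infty}\frac1\ell\sum_{i\le\ell}h_i\ge(\beta-\e)L\quad\text{almost surely.}
\]
We always have $h_i\le kL$. If (a) holds, then $h_i\le(\beta+\e)L+O(1)$. If (a) holds and (b) fails, then $h_i\le(\beta+\e-\theta/2)L+O(1)$. Hence (b) fails with upper density $O(\e)$.

\noindent{\bf Step 4: condition (c).}
The digits are independent, so $Q_{iL}$ contains $[-2^{(i-1)L},2^{(i-1)L}]^k$ outside a set of indices of upper density $O(2^{-L})$. Since $\cL(x,T)\le(2T)^k$, we have
\[
\cL(x,2^{(i+1)L})\le2^{2kL/\e}\cL(x,2^{(i-1)L})
\]
outside a set of indices of upper density at most $\e$. Together these give (c).
\end{proof}

\section{Rigidity of measures of maximal growth}\label{s:rigid}
We use two known results.

\begin{thm}[\cite{Ho}]\label{ratio}
Let $\mu$ be an ergodic measure with $\mu(\Omega)=1$, and let $f\in L^1(\mu)$. For almost every $x$,
\[
\frac1{\cL(x,T)}\int_{[-T,T]^k}f(xu_t)\,dt\to\mu(f)\quad\text{as }T\to\infty .
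\]
\end{thm}

\begin{thm}[\cite{Bu,Ro,Wi}]\label{brw}
Let $\G'<\SO(m,1)^\circ$ be Zariski dense and convex cocompact. Up to a scalar, the Burger-Roblin measure is the only Radon measure on the frames with backward endpoint in the limit set of $\G'$ which is invariant under the expanding horospherical subgroup.
\end{thm}

The aim of this section is the following theorem.

\begin{thm}\label{rigid}
Let $\beta>\beta_0$ and $\beta\ge\beta^*$. Let $\mu$ be an ergodic measure with $\mu(\Omega)=1$ and growth at least $\beta$, such that $\mu(YV)=0$ for all $Y\in\cY$. Then either $\mu$ is proportional to $m^{\BR}$, or $\mu$ is carried by a set $[g_0]Hv_r$, where $P=P_{g_0}$ is not closed and $\delta_P\ge\beta$.
\end{thm}

The elements of $V$ which multiply $\mu$ by a constant form a closed subgroup. We first treat the case where this subgroup is all of $V$.

\begin{lem}\label{char}
If every element of $V$ multiplies $\mu$ by a constant, then $\mu$ is proportional to $m^{\BR}$.
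\end{lem}
\begin{proof}
We have $\mu(Bv_{-r})=2^{-cr}\mu(B)$ for some $c$. By Theorem \ref{brw}, it suffices to show that $c=0$. Suppose $c>0$; the other sign is symmetric.

Fix $b>1$. Let $E_s$ be the set of $x\in\Omega$ such that $\Lambda_x$ contains a point $z=(t,r)$ with $|z|\le b2^s$ and $r\ge2^s/b$. For such $x$ we have $xu_{z'}\in\Omega$ whenever $|z'-z|\le1$. By Fubini's theorem,
\[
\mu(E_s)\ll_b2^{(k+1)s}2^{-c2^s/b},
\]
which is summable in $s$. So for almost every $x$, each limit $y\in\cR$ of the sequence $xa_{-s}$ has $\Lambda_y\subset\{r\le0\}\cup\{\infty\}$. By Lemma \ref{deep}(1), $y\in Y_\partial$. Then $x\in Y_\partial V$ by \eqref{YV}, a contradiction.
\end{proof}

\begin{prop}\label{drift}
Suppose that, for some small $r_1>0$, no $v_r$ with $0<|r|\le r_1$ multiplies $\mu$ by a constant. Then $\mu$ is carried by $[g_0]HV$ for some $g_0$ with $P_{g_0}$ Zariski dense.
\end{prop}
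\begin{proof}
Take $\e$ small in terms of $\theta\kappa$, and then $L$ large as in Proposition \ref{window}. Put $r_2=c\,r_12^{-2L}$ and $r_3=c\,r_22^{-2L}$, where $c=c(\G)$ is a small constant.

Call $x$ generic if Theorem \ref{ratio} holds at $x$ for all $f\in C_c(X)$. If $x$ and $xv_r$ are both generic, then $v_r$ multiplies $\mu$ by a constant, because $v_r$ commutes with $U$. Let $\Omega'$ be the closed $1$-neighborhood of $\Omega$. Let $K\subset\Omega'$ be a compact set of generic points with $\mu(\Omega'-K)\le\eta$, where $\eta$ is very small in terms of $\e$, $L$ and $\mu(\Omega')$. Then $K$ is at positive distance from $\bigcup\{Kv_r:r_3\le|r|\le r_1\}$. Let $\eta_1>0$ be very small compared with this distance.

Choose an event $\cA$ of positive probability on which the following hold for all $\ell,T\ge\ell_0$:
\begin{itemize}
\item at most $O(\e\ell)$ indices $i\le\ell$ are not good;
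\item the measure of $\{t\in[-T,T]^k:xu_t\in\Omega'-K\}$ is at most $2\eta\cL(x,T)$;
\item the measure of $\{t\in[-T,T]^k:xu_t\in\Omega'\}$ is at most $2\mu(\Omega')\cL(x,T)$.
\end{itemize}

\noindent{\bf Step 1: no divergence at good scales.}
Let $x,x'$ come from two outcomes in $\cA$. Let $s=iL$ be large, with $i$ good for the first outcome. Suppose that
\[
x'a_{-s}=xa_{-s}g,\qquad d(g,e)\le\eta_1,\qquad\|gw_0-w_0\|\ll2^{2L}r_22^{-s}.
\]
We claim that $\|gw_0-w_0\|<r_22^{-s}$.

Write $g=\exp(\zeta)h$ with $h\in H$, where $\zeta$ lies in the $H$-invariant complement $\mathfrak r\simeq w_0^\perp$ of the Lie algebra of $H$. Let $p(t)=\langle\zeta w_0,u_t\mathsf e\rangle$, so that $\|p\|\asymp\|gw_0-w_0\|$. For $t\in[-4,4]^k$, write $hu_{\phi(t)}=u_tb(t)$, where $b(t)$ lies in the parabolic subgroup of $H$ opposite to $U$. Then $b(t)$ is $O(\eta_1)$-close to $e$, and $\phi$ is $O(\eta_1)$-close to the identity in $C^1$. We have
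\[
gu_{\phi(t)}a_s=u_ta_s\exp\big(\operatorname{Ad}(a_{-s}u_{-t})\zeta\big)\,a_{-s}b(t)a_s .
\]
By \eqref{scale}, the $V$-component of $\operatorname{Ad}(a_{-s}u_{-t})\zeta$ is $2^sp(t)$, and its other components are $O(2^{-s})$. Hence
\begin{equation}\label{shear}
d\big(x'u_{2^s\phi(t)},\,xu_{2^st}\,v_{2^sp(t)}\big)\ll\eta_1,\qquad|2^sp(t)|\le r_1 .
\end{equation}

Suppose that the claim fails. By Lemma \ref{poly} and condition (b), the set of $\tau=2^st\in Q_s$ with $xu_\tau\in\Omega$ and $|p(t)|\ge2^{-2L}\|p\|$ has measure at least $m_s/2$. On this set $|2^sp(t)|\ge r_3$, and both $xu_\tau$ and $x'u_{2^s\phi(t)}$ lie in $\Omega'$.

By \eqref{shear}, $\cL(x',2^{s+1})\ll\mu(\Omega')\cL(x,2^{s+2})$. So the times at which one of the two points lies in $\Omega'-K$ have measure
\[
\ll\eta\,\mu(\Omega')\cL(x,2^{s+2})\le\eta\,\mu(\Omega')2^{2kL/\e}m_s,
\]
by condition (c). For $\eta$ small, both points therefore lie in $K$ at some time of our set. This contradicts \eqref{shear} and the choice of $\eta_1$.

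\noindent{\bf Step 2: there are few types of orbit.}
For $x\in\Omega$, let $g\in\tilde\Omega$ be its lift. Define $\gamma_i\in\G$ by $\gamma_i^{-1}ga_{-iL}\in\tilde\Omega$, and put $w_i=\gamma_i^{-1}gw_0$. Fix a partition of $\tilde\Omega$ into finitely many cells of diameter much smaller than $\eta_1$, and fix $i_0$ with $2^{-i_0L}$ much smaller than $\eta_1$. The \emph{$i$-th label} of $x$ consists of
\begin{itemize}
\item the cell containing $g$;
\item the elements $\gamma_1,\dots,\gamma_{i+i_0}$;
\item the cube containing $w_i$ in a grid of side $r_22^{-iL}$ in $\R^{n,1}$.
\end{itemize}
We claim that the $\ell$-th label takes $\ll2^{(\beta+O(\e))\ell L}$ values on $\cA$, where the constant in $\ll$ is independent of $\ell$.

At the cost of a factor $2^{\ell+i_0}$, we may fix the set of good indices up to $\ell+i_0$. Suppose that the $(i-1)$-st label is given, with $i$ large. It determines $P_g$ with error less than $1$ on the ball of radius $L+R_0$ about $\gamma_{i+i_0-1}o$. So if $i+i_0-1$ is good, condition (a) leaves at most $2^{(\beta+\e)L}$ choices for $\gamma_{i+i_0}$.

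Now let $g,g'$ share the $(i-1)$-st label and $\gamma_{i+i_0}$. The element $g^{-1}g'$ is much closer to $e$ than $\eta_1$, and its conjugate by $a_{(i+i_0)L}$ is bounded. Hence $d(ga_{-iL},g'a_{-iL})\le\eta_1$. Also $\|w_i-w_i'\|\ll2^{2L}r_22^{-iL}$. If $i$ is good, Step 1 gives $\|w_i-w_i'\|\ll r_22^{-iL}$. This leaves $O(1)$ choices for the new cube, independently of $L$.

At each of the remaining $O(\e\ell)$ steps there are $2^{O(L)}$ choices. The claim follows.

\noindent{\bf Step 3: closing.}
By the reverse martingale theorem, almost surely on $\cA$ the conditional probabilities $\Pb(\cA\mid\mathcal F_s)$ have a positive limit. Fix such an outcome. For $\ell$ large, put $S=\ell L$ and $J=\lfloor\kappa S\rfloor$. The set of $\tau\in Q_{S+J}$ such that $xu_\tau$ comes from an outcome in $\cA$ has measure $\gg m_{S+J}\ge2^{(\beta-\e)(S+J)}$. By Step 2, one value of the $\ell$-th label is taken on a set of $\tau$ of measure $\gg2^{\beta J-O(\e)S}$.

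Inside a cube of side $2^S$, a given label is taken only on a set of bounded measure. Indeed, suppose that two lifts $g$ and $\gamma gu_\tau$ in $\tilde\Omega$, with $|\tau|\ll2^S$, have the same $\gamma_\ell$. Then $\gamma$ moves $ga_{-S}o$ a bounded distance. There are $O(1)$ such $\gamma$, and for each of them $\tau$ is confined to a set of bounded measure.

So our label occurs in $\gg2^{\beta J-O(\e)S}\ge2^{(k-1+\theta)J}$ different dyadic cubes of side $2^S$. The corresponding vectors $w_\ell$ lie in a single cube of side at most $2^{-S}\le2^{-J/\kappa}$. Lemma \ref{closing} applies with $s_\ell=S+J$. There are only countably many Zariski dense hyperplanes, so the proposition follows by ergodicity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
By Lemma \ref{char} and Proposition \ref{drift}, we may assume that $\mu$ is carried by $[g_0]HV$. The hyperplane $P=P_{g_0}$ is not closed, since $\mu(YV)=0$ for all $Y$.

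Fix $\xi\in\Lambda$ and a compact set of frames in $G$ with backward endpoint $\xi$. Since $\G$ has no parabolic elements, a $U$-orbit visits the image of this set only during a bounded set of times. As $\cL(x,T)\to\infty$, Theorem \ref{ratio} shows that the frames with backward endpoint in $\G\xi$ form a null set.

If $x$ lies in $[g_0]Hv_r$ for two values of $r$, then its backward endpoint is a point of tangency of two translates of $P$. There are only countably many such points. So $r$ is a well-defined $U$-invariant function almost everywhere, and it is constant.

Apply Theorem \ref{ratio} to a set $[g_0]K'v_r$ of positive measure, with $K'\subset H$ compact. By Proposition \ref{window}, for every $\e>0$ and all large $s$, some ball of radius $s+O(1)$ in $P$ contains $\gg2^{(\beta-\e)s}$ points of $\G_Pg_0o$.

On the other hand, put $\delta'=\max\{\delta_P,k/2\}$. In the metric of curvature $-1$, the bottom of the spectrum of $\G_P\ba P$ is $\delta'(k-\delta')$ \cite{Su}. So integration over balls of radius $s$ has norm $O((1+s)2^{\delta's})$ on $L^2(\G_P\ba P)$. Since the injectivity radius is bounded below, each ball of radius $s$ contains $O((1+s)2^{\delta's})$ orbit points. As $\beta>k/2$, we get $\delta_P\ge\beta$.
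\end{proof}

\section{Measures on non-closed orbits}\label{s:upper}
\begin{thm}\label{upper}
Suppose that $\beta^*>\max\{\beta_0,\delta-1\}$. Then there is a non-homogeneous ergodic measure carried by a set $[g_0]Hv_r$, where $P=P_{g_0}$ is not closed and $\delta_P\ge\beta^*$.
\end{thm}
\begin{proof}
Let $Y_j\in\cY$ increase to the union of all members of $\cY$. Let $\beta_j'$ increase strictly to $\beta^*$, with $\beta_1'>\beta_0$. Since $\beta_j'<\beta(Y_j)$, there are $\rho_j\in(0,1)$, $y_j\in\Omega^+$ and $S_j$ such that $d_{Y_j}(y_j)\ge\rho_j$ and
\[
\sN:=\sN_{S_j}(y_j)\ge j\rho_j^{-k}2^{\beta_j'S_j}.
\]
Replace $S_j$ by the integer $s\le S_j$ which maximizes $2^{-\beta_j's}\sN_s(y_j)$. Then, in addition,
\begin{equation}\label{record}
\sN_{S_j-s}(y_j)\le2^{-\beta_j's}\,\sN\qquad(0\le s\le S_j).
\end{equation}
Note that $S_j\to\infty$. Let $\mu_j$ be the image of Lebesgue measure on $[0,2^{S_j})^k$ under $t\mapsto y_ja_{S_j}u_t$, divided by $\sN$. We say that a descendant of $y_j$ at depth $S_j-s$ has level $s$.

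Let $O\subset X$ be open and bounded. There is $s_0$ such that, whenever $y_ja_{S_j}u_t\in Oa_s$ with $s\ge0$, the node of level $s+s_0$ containing $t$ lies in $\Omega^+$. By \eqref{record}, a subsequence of $\mu_j$ converges to a Radon measure $\mu$ with
\begin{equation}\label{decay}
\mu(Oa_s)\ll_O2^{(k-\beta^*)s}\qquad(s\in\mathbb N).
\end{equation}
The measure $\mu$ is non-zero, since $\mu_j(\Omega^+\{u_t:t\in[0,1]^k\})\ge1$. It is $U$-invariant, since $2^{(k-1)S_j}=o(\sN)$. It is carried by $\cE$, since $\Lambda_x$ contains a point of norm $\gg2^{S_j}$ for every $x$ in the support of $\mu_j$.

We claim that $\mu(YV)=0$ for $Y\in\cY$. For $s_1\ge s_0$ and $\rho>0$ small, consider the open set
\[
O(s_1,s_2)=\{x\in O:d_Y(xa_{-s})<\rho\text{ for all integers }s_1\le s\le s_2\}.
\]
A node of level $s_1$ which contributes to $\mu_j(O(s_1,s_2))$ lies at the end of a run of nodes with $d_Y<\rho_Y$. This run either begins just below a level $s>s_2$ with $d_Y\ge\rho_Y$, or extends up to $y_j$. By Lemma \ref{count}(2) and \eqref{record}, for large $j$,
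\[
\mu_j(O(s_1,s_2))\ll_{Y,s_1}\sum_{s>s_2}2^{-(\beta_1'-\beta_0)s}+\frac1j .
\]
Let $j\to\infty$ and then $s_2\to\infty$. The claim follows from \eqref{YV}.

After translating by an element of $A$ and rescaling, we may assume $\mu(\Omega)=1$. In the notation of \S\ref{s:window}, \eqref{decay} gives
\[
\Pb\big(m_s\le2^{(\beta^*-\e)s}\big)\le2^{(\beta^*-\e)s}\tau_s(\Omega^+)\ll2^{-\e s}.
\]
So $\mu$ has growth at least $\beta^*$. Almost every ergodic component which charges $\Omega$ therefore satisfies, after rescaling, the hypotheses of Theorem \ref{rigid} with $\beta=\beta^*$.

Finally, $m^{\BR}(Oa_s)=2^{(k+1-\delta)s}m^{\BR}(O)$. Since $\beta^*>\delta-1$, \eqref{decay} shows that $\mu$ dominates no positive multiple of $m^{\BR}$. So almost no component is proportional to $m^{\BR}$, and the second alternative of Theorem \ref{rigid} holds for almost all components that charge $\Omega$.
\end{proof}

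\begin{proof}[Proof of Theorem \ref{exotic}]
Choose $x=[g]\in\cR$ with $P_g=P$. For every $Y\in\cY$ we have $d_Y(x)>0$, since $P$ is not closed. The number $\sM_s(x)$ counts, among others, the points of a $\G_P$-orbit. By Lemma \ref{count}(1), $\beta(Y)\ge\delta_P$. Since $\delta-1>k-1$, we get $\beta^*\ge\delta_P>\max\{\beta_0,\delta-1\}$. Apply Theorem \ref{upper}.
\end{proof}

\section{Lower bound for the number of returns}\label{s:lower}
In this section we prove the following.

\begin{thm}\label{lower}
Suppose that $\beta_0<\delta-1$ and $\beta^*\le\delta-1$. For every $\e>0$ there is $Y\in\cY$ with the following property. For every $\rho>0$, all large $s$, and all $x\in\Omega$ with $d_Y(xa_{-s})\ge\rho$,
\[
\cL(x,s2^s)\ge2^{(\delta-1-\e)s}.
\]
\end{thm}

Let $\cC^*\subset\cC$ be the set of hyperplanes which meet the interior of $\cH$, and let $\lambda$ be the $G$-invariant measure on $\cC$. We use the case of hyperplanes in Miller's classification, stated on $G/H=\cC$.

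\begin{thm}[{\cite[Thm.~1.4]{Mi}}]\label{miller}
Every $\G$-invariant ergodic Radon measure on $\cC^*$ is proportional to $\lambda|_{\cC^*}$, or to the counting measure of a $\G$-orbit which is closed in $\cC$.
\end{thm}

\subsection{A reversible walk}
Fix $R$ with $\cH\subset\G B(o,R-1)$; we may assume that $R_0>R$. Let $W^\circ$ be the set of $w$ such that $P_w$ meets $\cH_{\rho_0}\cap B(o,R)$. Its closure $W$ is a compact subset of $\cC^*$. Let $\chi:\cC\to[0,1]$ be continuous, with $\{\chi>0\}=W^\circ$, and with $\chi(w)=1$ whenever $P_w$ meets $\cH_{2\rho_0}\cap B(o,R-\frac12)$. For $L$ large, $w\in W$ and $|\sigma|\le L$, put
\[
Z(w)=\sum_{|\sigma|\le L}\chi(\sigma^{-1}w),\qquad q(w,\sigma)=\frac{\chi(\sigma^{-1}w)}{Z(w)} .
\]
We will see that $Z\ge1$ on $W$. So $q$ defines a continuous Markov chain on $W$. We write $\sigma_1,\sigma_2,\dots$ for its steps, $\gamma_\ell=\sigma_1\cdots\sigma_\ell$, and $w_\ell=\gamma_\ell^{-1}w$.

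Call $\gamma o$ a \emph{vertex} of $P_w$ if $\gamma^{-1}w\in W$, and give it the weight $\chi(\gamma^{-1}w)$. The points $\gamma_\ell o$ perform a reversible walk on the vertices, in which an edge has conductance equal to the product of the weights of its ends. We represent boundary points by future null vectors of norm one.

\begin{lem}\label{walk}
Let $L$ be large. There is $c>0$ such that the following hold uniformly in $w\in W$.
\begin{enumerate}
\item The points $\gamma_\ell o$ converge almost surely to some $\xi\in\partial P_w$. Outside an event of probability $O(2^{-c\ell})$, we have $|\gamma_\ell|\ge c\ell$, and the direction of $\gamma_\ell o$ is within $O(2^{-c\ell})$ of $\xi$.
\item The law $\omega_w$ of $\xi$ satisfies $\omega_w\{\xi:|\langle y,\xi\rangle|\le\e\}\to0$ as $\e\to0$, uniformly over $y\in w^\perp$ with $\|y\|=1$.
\end{enumerate}
\end{lem}
\begin{proof}
Fix $\xi_0\in\partial P_w\cap\Lambda$. By Lemma \ref{deep}(3), every vertex is within bounded distance of a frame $g$ with $P_g=P_w$, $g^-=\xi_0$ and $[g]\in\cR$. For these frames $d_{Y_\partial}$ is bounded below.

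Iterate Lemma \ref{branch} and use \eqref{neardeep}. For each $j$, this gives the vertex $\gg2^{\beta_2jL_0}$ \emph{successors} of order $j$. They are vertices of weight one, at distance $jL_0+O(1)$, and they are reached by steps of bounded length through vertices of weight one. A vertex is a successor of order $j$ of only $O(1)$ vertices, because these lie near one point of its ray toward $\xi_0$.

Fix $j$ so large that every vertex has $b$ successors and is the successor of at most $b/8$ vertices, for some $b$. Let $L$ exceed the distance from a vertex to its successors. For a finitely supported function $f$ on the vertices,
\[
b\sum_y\chi(y)f(y)^2\le2\sum_{y\to y'}\chi(y)\big(f(y)-f(y')\big)^2+\frac b4\sum_{y'}\chi(y')f(y')^2 ,
\]
where $y\to y'$ means that $y'$ is a successor of $y$. So the Markov operator has norm at most $2^{-c}$ on $\ell^2(\chi Z)$, for some $c>0$. After one step, the law of the walk has bounded norm in this space. Hence
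\begin{equation}\label{kernel}
\Pb(\gamma_\ell o\in S)\ll2^{-c\ell}(\#S)^{1/2}
\end{equation}
for every set $S$. Taking $S$ to be a ball of radius a small multiple of $\ell$ gives the linear escape. Since the steps are bounded, (1) follows after decreasing $c$.

Next, the $\omega_w$-measure of a ball $B(\xi_1,2^{-D})$ tends to $0$ uniformly as $D\to\infty$. Indeed, suppose that $\xi$ lies in this ball and that (1) holds at time $D$. Then the geodesic from $o$ to $\gamma_Do$ passes close to the point $y_1$ at distance $cD/2$ on the ray toward $\xi_1$. By hyperbolicity, the walk comes within $O(\log D)$ of $y_1$, necessarily at a time $\gg D$. By \eqref{kernel}, this has probability $o(1)$.

Let $P'$ be a hyperplane of $P_w$, and let $f(y)$ be the probability that the walk from the vertex $y$ converges to a point of $\partial P'$. By the previous paragraph, $f(y)\le1/2$ when $y$ is far from $P'$. Since $\beta_2>k-1$, every vertex has a successor of bounded order which is that far from $P'$. So $\sup f<1$, and $f=0$ by martingale convergence. Thus $\omega_w$ vanishes on proper subspheres of $\partial P_w$. By (1), $\omega_w$ depends continuously on $w$, and (2) follows by compactness.
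\end{proof}

\subsection{Stationary measures}
The next proof adapts an entropy argument which goes back to Ledrappier \cite{Le}; see also \cite{EL}. It uses local entropy averages \cite{HS} and an entropy form of the subcritical projection inequality of \cite{BH}.

\begin{prop}\label{stiff}
For every stationary probability measure $\nu$ of the chain, the measure $\nu/(\chi Z)$ on $W^\circ$ extends to a $\G$-invariant Radon measure on $\cC^*$.
\end{prop}
\begin{proof}
We may assume that $\nu$ is ergodic. Start the chain at a point $w$ with law $\nu$. Note that $\nu(W^\circ)=1$ and that $\log\chi$ is $\nu$-integrable. By Gibbs' inequality and stationarity,
\[
\Ent(\sigma_1\mid w_1)\le-\Eb\log q(w_1,\sigma_1^{-1})=\Eb\log Z(w)-\Eb\log\chi(w_1)=\Ent(\sigma_1\mid w).
\]
Suppose that equality holds. Then $(w,\sigma_1)$ and $(w_1,\sigma_1^{-1})$ have the same law. This says that $\nu/(\chi Z)$ is preserved by the partial maps of $W^\circ$ given by elements with $|\sigma|\le L$. By Lemma \ref{deep}(2), these generate all partial maps of $W^\circ$ given by $\G$, and $\G W^\circ=\cC^*$. The proposition would follow. It therefore suffices to prove that
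\[
\Delta:=\Ent(\sigma_1\mid w_1)-\Ent(\sigma_1\mid w)\ge0 .
\]

Let $\cD_r$ be the partition of $\R^{n,1}$ into dyadic cubes of side $2^{-r}$, and let $\pi=(\sigma_1,\dots,\sigma_\ell)$. By stationarity and the Markov property, as $r\to\infty$,
\begin{multline}\label{entdiff}
\Ent(\cD_r(w_\ell)\mid\pi)-\Ent(\cD_r(w)\mid\pi)\\
=\Ent(\pi\mid\cD_r(w_\ell))-\Ent(\pi\mid\cD_r(w))\to\ell\Delta .
\end{multline}

Fix $m\in\mathbb N$. For a subspace $F$, let $h_r(w,F)$ be the entropy at scale $2^{-r-m}$ of the projection to $\R^{n,1}/F$ of the normalized restriction of $\nu$ to $\cD_r(w)$. For a null vector $\xi$, put
\[
\Phi_r(w,\xi)=h_r(w,\R\xi)+h_r(w,\xi^\perp)-h_r(w,0).
\]
Then $|\Phi_r|\ll m$. We claim that
\begin{equation}\label{subcrit}
\int\Phi_r(w,\xi)\,d\omega_w(\xi)\ge-o(m)\quad\text{as }m\to\infty,
\end{equation}
uniformly in $w$ and in $r\ge m$.

Take $n$ independent samples $\xi_1,\dots,\xi_n$ from $\omega_w$. By Lemma \ref{walk}(2), for each $\eta>0$ they form, with probability at least $1-\eta$, a basis of $w^\perp$ whose determinant is $\gg_\eta1$. The set $\cD_r(w)\cap\cC$ lies within $O(2^{-2r})$ of $w+w^\perp$. For such a basis, subadditivity of entropy and Han's inequality give
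\[
\sum_ih_r(w,\xi_i^\perp)\ge h_r(w,0)-O_\eta(1),\qquad\sum_ih_r(w,\R\xi_i)\ge(n-1)h_r(w,0)-O_\eta(1).
\]
Adding these and taking expectations proves \eqref{subcrit}.

Now fix a value of $\pi$. Let $\nu_\pi$ be the conditional law of $w$; it has a continuous density with respect to $\nu$. Write $\gamma=\gamma_\ell$, let $\xi_\gamma$ be the direction of $\gamma o$, and put $j=\lfloor|\gamma|/m\rfloor$. Up to bounded overlap, the cells of $\gamma\cD_r$ are rectangular boxes. Their side is $2^{|\gamma|-r}$ along $\xi_\gamma$, is $2^{-|\gamma|-r}$ across $\xi_\gamma^\perp$, and is $2^{-r}$ in the remaining directions.

Let $\mathcal B_s$ be the partition obtained by increasing to $2^{-s}$ each side shorter than $2^{-s}$. Up to an error $O(m)$ in entropy, $\mathcal B_{r-jm}$ is $\cD_{r-jm}$ and $\mathcal B_{r+jm}$ is $\gamma\cD_r$. Each cube of $\cD_s$ meets $O(1)$ cells of $\mathcal B_s$, so
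\[
\Ent_{\nu_\pi}(\mathcal B_{s+m})-\Ent_{\nu_\pi}(\mathcal B_s)\ge\Ent_{\nu_\pi}(\mathcal B_{s+m}\mid\cD_s)-O(1).
\]
On small cubes, the normalized restrictions of $\nu_\pi$ and $\nu$ are close in total variation, on average. Summing over $s$, we obtain for large $r$
\begin{multline*}
\Ent_{\nu_\pi}(\gamma\cD_r)-\Ent_{\nu_\pi}(\cD_r)\ge-O(j+m)\\
+\sum_{i=1}^j\int\Big(h_{r-im}(w,\R\xi_\gamma)-h_{r-im}(w,0)+h_{r+(i-1)m}(w,\xi_\gamma^\perp)\Big)d\nu_\pi(w).
\end{multline*}
Average over $\pi$ and over $r\le r_0$, and let $r_0\to\infty$. Bounded shifts of $r$ do not affect the average, so \eqref{entdiff} gives
\[
\ell\Delta\ge\liminf_{r_0\to\infty}\frac1{r_0}\sum_{r\le r_0}\Eb\big[j\,\Phi_r(w,\xi_{\gamma_\ell})\big]-O(L\ell/m+m).
\]

By Kingman's theorem, $|\gamma_\ell|/\ell$ converges in $L^1$ to a constant at most $L$. By Lemma \ref{walk}(1), $\xi_{\gamma_\ell}$ is within $2^{-m}$ of $\xi$ with probability tending to $1$. In that case, replacing $\xi_{\gamma_\ell}$ by $\xi$ changes $\Phi_r$ by $O(1)$. Divide by $\ell$ and let $\ell\to\infty$. By \eqref{subcrit}, $\Delta\ge-L\cdot o(m)/m$. Letting $m\to\infty$ gives $\Delta\ge0$.
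\end{proof}

For $w\in W$ and $Y\in\cY$, put $d_Y(w)=\min_{w'\in\cC_Y}\|w'-\langle w',w\rangle w\|$. This is comparable to $d_Y([g])$ for bounded $g$ with $gw_0=w$.

\begin{cor}\label{rate}
There is $C$, independent of $L$, such that for every large $L$ there is $Y\in\cY$ with the following property. For every $\rho>0$, all large $\ell$, and all $w\in W$ with $d_Y(w)\ge\rho$,
\[
\Eb\sum_{i<\ell}\log Z(w_i)\ge\ell\big((\delta-1)L-C\big).
\]
\end{cor}
\begin{proof}
Let $y\in w^\perp$. We have $\|\gamma_\ell^{-1}y\|\gg|\langle y,\gamma_\ell o\rangle|$, and also $\|\gamma_\ell^{-1}y\|\gg2^{-L\ell}\|y\|$. By Lemma \ref{walk}, there is $\ell_1$ such that
\[
\Eb\log\big(\|\gamma_{\ell_1}^{-1}y\|/\|y\|\big)\ge1
\]
for all $w$ and $y\ne0$. As in \cite{EM}, it follows that for small $a>0$ and every $Y\in\cY$, the function $f_Y=d_Y^{-a}$ satisfies
\[
\Eb f_Y(w_{\ell_1})\le c'f_Y(w)+O_Y(1)\quad\text{with }c'<1 .
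\]

Consider a sequence $Y_j$ exhausting $\cY$, starting points with $d_{Y_j}\ge\rho_j$, and times $\ell_j$ which are large enough in terms of $\rho_j$. Every limit $\nu$ of the averaged laws of $w_i$, $i<\ell_j$, is stationary. Each $f_Y$ is $\nu$-integrable, so $\nu$ gives no mass to closed orbits. By Proposition \ref{stiff} and Theorem \ref{miller}, $\nu$ is proportional to $\chi Z\lambda$.

By Jensen's inequality,
\[
\int\log Z\,d\nu\ge\log\frac{\int\chi Z\,d\lambda}{\int\chi\,d\lambda}.
\]
There are $\gg2^{\delta L}$ elements $\sigma$ with $|\sigma|\le L$. For each of them, the hyperplanes passing close to both $o$ and $\sigma o$ have $\lambda$-measure $\gg2^{-L}$, and satisfy $\chi(w)\chi(\sigma^{-1}w)=1$. So $\int\chi Z\,d\lambda\gg2^{(\delta-1)L}$. Since $\log Z$ is continuous on $W$, a failure of the corollary for every $Y$ would contradict these bounds.
\end{proof}

\subsection{Proof of Theorem \ref{lower}}
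Put $\beta=\delta-1>k/2$. It suffices to prove the theorem with $O(\e)$ in place of $\e$. Take $L$ large in terms of $\e$, and $Y$ as in Corollary \ref{rate}, enlarged so that $\beta(Y)<\beta+\e$.

\noindent{\bf Step 1: balls.}
Let $w\in W$ with $d_Y(w)\ge\rho$. The number of possible paths of length $\ell$ is at least
\[
\sum_\pi\prod_{i=1}^\ell\chi(w_i)=\Eb\prod_{i<\ell}Z(w_i)\ge2^{(\beta-\e)\ell L},
\]
by Jensen's inequality and Corollary \ref{rate}.

If $b$ is a Busemann function on $P_w\simeq\bH^{k+1}$, the integral of $2^{-kb/2}$ over a ball $B(y,L)$ is $\ll L2^{kL/2}2^{-kb(y)/2}$. Iterate this, with $b$ decreasing at unit speed from $o$ toward a given vertex at distance $D$. We find that at most
\[
(O(L))^\ell\,2^{k(\ell L-D)/2}\le2^{\e\ell L}2^{k(\ell L-D)/2}
\]
paths end at that vertex. By Lemma \ref{count}(1), there are $\ll_\rho2^{(\beta+\e)D}$ vertices within distance $D$.

Since $\beta>k/2$, most paths must end at distance $D\ge(1-O(\e))\ell L$. So there are at least $2^{(\beta-O(\e))\ell L}$ vertices within distance $\ell L$. In view of \eqref{neardeep}, we have shown that for all large $s$,
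\begin{equation}\label{balls}
\sM_s(y)\ge2^{(\beta-O(\e))s}\quad\text{for all }y\in\cR\text{ with }d_Y(y)\ge\rho .
\end{equation}

\noindent{\bf Step 2: horospheres.}
Let $x\in\Omega$ with $d_Y(xa_{-s})\ge\rho$. The frame $xa_{-s}$ is within $O(2^{-s})$ of $\cR$. By \eqref{neardeep} and Lemma \ref{deep}(3), there is $t_1=O_\rho(1)$ such that $[g]:=xa_{-s}u_{t_1}\in\cR$.

Let $j$ be a multiple of $L_0$ close to $C'\e s$, where $C'$ is a large constant. Iterating Lemma \ref{branch} gives $y=[g]u_{t_2}a_j\in\cR$ with $|t_2|\le2$ and $d_Y(y)\gg_\rho1$. By \eqref{balls} and Lemma \ref{count}(1), for $C'$ large, $\sM_{s+j}(y)$ is much larger than $\sM_{s+O(1)}([g])$.

Each orbit point counted by $\sM_{s+j}(y)$ is within $O(1)$ of some $gu_ta_io$. If $|t|\ge10$ or $i\le0$, then the geodesic from the base point of $y$ to that point passes within $O(1)$ of $go$. So the point is counted by $\sM_{s+O(1)}([g])$. The same is true if $|t|\le10$ and $0\le i\le s+C''$, for any fixed $C''$.

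Hence at least $2^{(\beta-O(\e))s}$ orbit points have $|t|\le10$ and $s+C''\le i\le s+2j+O(1)$. For these, $\Lambda_{[g]}$ meets $B(t,2^{-s-1})$ if $C''$ is large. Then $[g]u_{t'}a_s\in\Omega$ whenever $|t'-t|\le2^{-s-1}$. A ball of radius $2^{-s}$ in $\R^k$ accounts for $O(2^{2kj})$ of our orbit points. Therefore $\cL(x,s2^s)\ge2^{(\beta-O(\e))s}$.\qed

\section{Measure classification}
\subsection{Proof of Theorem \ref{main}}
Let $\mu$ be an ergodic measure. Suppose first that $\mu(YV)>0$ for some closed orbit $Y$ meeting $\cE$. The closed set $\{r:xv_{-r}\in Y\}$ is a $U$-invariant function of $x$, so it is constant almost everywhere. Hence a $V$-translate of $\mu$ is carried by $Y\cap\cE$. The stabilizer of $Y$ is Zariski dense and convex cocompact, and $U$ is horospherical in $H$. By Theorem \ref{brw}, $\mu$ is homogeneous.

Now suppose that $\mu(YV)=0$ for all $Y\in\cY$. After translating by an element of $A$ and rescaling, we may assume $\mu(\Omega)=1$. By hypothesis $\beta_0<\delta-1$, and no non-closed hyperplane has $\delta_P\ge\delta-1$. So Theorem \ref{upper} gives $\beta^*\le\delta-1$.

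By Theorem \ref{lower}, $\mu$ has growth at least $\delta-1$. Apply Theorem \ref{rigid} with $\beta=\delta-1$. Its second alternative is excluded by hypothesis, so $\mu$ is proportional to $m^{\BR}$.\qed

\begin{proof}[Proof of Corollary \ref{arith}]
Let $\G_0$ be an arithmetic lattice containing $\G$. If $P$ is Zariski dense, its stabilizer in $G$ is defined over the field of definition of $\G_0$, and so it meets $\G_0$ in a lattice. The $\G_0$-orbit of the normal vector is then closed and discrete, so $P$ is closed. Thus for a non-closed $P$, the group $\G_P$ preserves a subspace of dimension at most $k$. Hence $\delta_P\le k-1<\delta-1$, and Theorem \ref{main} applies.
\end{proof}

\subsection{Proof of Theorem \ref{example}}
We use the hybrid construction of \cite{GPS}. The congruence argument below is as in \cite{BT}. The reason why our hyperplane is not closed is the angle rigidity of \cite{FLMS}; see also \cite{BO}.

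Let $\mathbb K=\mathbb Q(\sqrt2)$. For $a=1,3$, put
\[
q_a=-\sqrt2\,x_0^2+x_1^2+\dots+x_{n-1}^2+ax_n^2 .
\]
Let $\Delta_a$ be the principal congruence subgroup of large level $m$ in $\SO(q_a)^\circ(\mathbb Z[\sqrt2])$. Through the substitution $x_n\mapsto\sqrt a\,x_n$, both groups become cocompact lattices in $G=\SO(q_1)^\circ$. They have the same stabilizer of the normal vector $e_n$ to $\Pi=\{x_n=0\}$.

Choose hyperplanes $P,\Pi_+,\Pi_-$ with normal vectors integral for $q_1$, as follows. The hyperplane $P$ crosses $\Pi$ at an angle different from $\pi/2$. The hyperplanes $\Pi_\pm$ lie on opposite sides of $\Pi$, and both are ultraparallel to $\Pi$ and to $P$.

For integral vectors $y,z$ and $\gamma\in\Delta_a$, the number $\langle\gamma y,z\rangle-\langle y,z\rangle$ is divisible by $m$, and its Galois conjugate is bounded. So it is either $0$ or $\gg m^2$ in absolute value. If it is $0$ and $y=z$, then $\gamma y=y$, since $q_a$ is anisotropic.

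For $m$ large, the images $\Sigma,S,\Sigma_\pm$ of $\Pi,P,\Pi_\pm$ in $M_1=\Delta_1\ba\bH^n$ are therefore closed, embedded, two-sided hypersurfaces. The $\Sigma_\pm$ are disjoint from each other and from $\Sigma\cup S$. The hypersurface $S$ always meets $\Sigma$ at the original angle, and distinct lifts of $\Sigma$ are very far apart. Likewise $\Sigma$ embeds in $M_3=\Delta_3\ba\bH^n$.

\noindent{\bf Step 1: a large stabilizer.}
Let $M^{(j)}\to M_1$ be the finite cover defined by $\{\gamma\in\Delta_1:\gamma e_n\equiv e_n\bmod m^j\}$. The image $\Sigma_j$ of $\Pi$ in $M^{(j)}$ is a copy of $\Sigma$, while the volume of the image $S_j$ of $P$ tends to infinity.

For small fixed $r$, the function $\min\{1,d(\cdot,\Sigma_j)/r\}$ on $S_j$ has bounded Dirichlet energy, and its $L^2$-norm tends to infinity. So on some component $S_j'$ of $S_j-\Sigma_j$, its Rayleigh quotient tends to $0$. By \cite{Su}, the critical exponent of $\pi_1(S_j')$ tends to $k$.

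\noindent{\bf Step 2: the manifold.}
Cut $M^{(j)}$ along $\Sigma_j$ and along the full preimages of $\Sigma_\pm$. Let $A_j$ be the component containing $S_j'$. Choose a boundary copy of $\Sigma_j$ which meets the closure of $S_j'$. Glue to it the component $B$ of $M_3$ cut along $\Sigma$ which lies on the opposite side. The result is a compact hyperbolic manifold with totally geodesic boundary. Let $\G$ be its fundamental group.

Every point of this manifold is within a distance $D$, independent of $j$, of its boundary. Indeed, every point of $A_j$ is within $\operatorname{diam}M_1$ of $\partial A_j$, and $B$ is one of at most two fixed compact manifolds. From the glued hypersurface, the common perpendicular of $\Pi$ and $\Pi_\pm$ leads to the boundary. So the limit sets are uniformly porous, and $\delta\le k+1-c$ with $c>0$ independent of $j$.

Normalize $\G$ so that $\Pi$ is a lift of the glued hypersurface, and so that the groups of the two adjacent pieces lie in $\Delta_1$ and $\Delta_3$. A lift of $S_j'$ adjacent to $\Pi$ spans a $\Delta_1$-translate $P'$ of $P$. By Step 1, for large $j$,
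\[
\delta_{P'}>\max\{k-c,\,k/2\}\ge\max\{\delta-1,\,k/2\}.
\]

\noindent{\bf Step 3: $P'$ is not closed.}
Suppose that $P'$ is closed for $\G$. Then it is closed for the subgroup $\G_B=\pi_1(B)<\Delta_3$. This subgroup has Fuchsian ends, and $P'$ crosses its boundary hyperplane $\Pi$. So $P'$ is Zariski dense for $\G_B$, and its normal line is the fixed space of a subgroup of $\Delta_3$.

This line is therefore spanned by a vector $(y',\sqrt3\,y_n')$ with $y'\in\mathbb K^n$ and $y_n'\in\mathbb K$. It is also spanned by a vector $(y,y_n)\in\mathbb K^{n+1}$. Here $y\ne0$ and $y_n\neq0$, because $P'$ crosses $\Pi$ obliquely. This forces $\sqrt3\in\mathbb K$, a contradiction.\qed

\begin{remark}
Cutting $M^{(j)}$ along $\Sigma_j$ alone gives arithmetic examples. The argument of Step 1 shows that, for a suitable component, $\delta\to n-1$. So Corollary \ref{arith} applies to infinitely many $3$-manifolds.
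\end{remark}

\end{document}
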